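# Link homology and Stein domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational Khovanov skein lasagna module of every Stein domain is nonzero. In particular, the module can be nonzero when $b_2^+>0$. We also show that it can be infinite-dimensional in a single degree for a simply connected four-manifold, which answers a question of Manolescu, Walker and Wedrich. The first section reduces both results to a bound on the Lee homology of cables. The second section estimates the homology of full twists and arc algebras. The third proves the bound, using a dg category of cables that becomes semisimple when the discriminant of the Frobenius extension is inverted.

**Contents**

1. Skein lasagna modules and a rank two Frobenius extension
2. Full twists and arc algebras
3. A dg category of cables

## 1. Skein lasagna modules and a rank two Frobenius extension

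### 1.1. Road map

Morrison, Walker and Wedrich [MWW1] extended Khovanov homology to an invariant $\mathcal S(W)$ of compact oriented smooth four-manifolds, the *skein lasagna module*. It is spanned by *fillings*, which are surfaces in $W$ that may end on small balls labelled by Khovanov homology classes. It has a homological grading, a quantum grading and a grading by $H_2(W)$. We use rational coefficients and the empty link in $\partial W$.

Manolescu and Neithalath [MN] expressed the module of a two-handlebody through the cables of its attaching link. Ren and Willis [RW] used this formula to distinguish an exotic pair of knot traces. They also proved that $\mathcal S(W)=0$ if $W$ contains a sphere of positive square. For $S^2\times S^2$ this was shown independently by Sullivan and Zhang [SZ].

The non-vanishing theorems of [RW] come from framings so negative that the cables have no homology in positive degrees. This is impossible when $b_2^+>0$. To our knowledge, it has been open whether any four-manifold with $b_2^+>0$ has a nonzero module. Our main result gives many such manifolds.

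**Theorem 1.1.** *For every Stein domain $W$, the empty filling is nonzero in $\mathcal S(W)$.*

A *Stein two-handlebody* is obtained from $B^4$ by attaching two-handles along a Legendrian link, each component with framing $tb-1$. Connected sums with the right-handed trefoil raise $tb$, and stabilizations lower it. Hence every symmetric integer matrix is the linking matrix of such a handlebody.

**Corollary 1.2.** *Every symmetric integral bilinear form is the intersection form of a simply connected four-manifold $W$ with $\mathcal S(W)\ne0$.*

Manolescu, Walker and Wedrich [MaWW] found a link in the boundary of $S^1\times B^3$ whose lasagna module is infinite-dimensional in a single degree. They asked whether each graded piece is finite-dimensional when the four-manifold is simply connected. The answer is negative.

**Theorem 1.3.** *Suppose that a Stein two-handlebody $W$ contains a torus $T$ of square zero with $[T]\neq0$. Then $\mathcal S(W)$ is infinite-dimensional in bidegree $(0,0)$ and homology class $0$.*

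For example, take the zero-trace of the right-handed trefoil, with $T$ the capped Seifert surface.

The proof uses the scheme of Khovanov and Robert [KR], in which a graded Frobenius extension is compared with its separable localization at the discriminant. The homology of all cables of a Legendrian link forms a module over one dg category. Ng's bound [Ng] forces the localization map of this module to factor through an explicit lattice, which lies in a single homological degree. We then compute the effect of the extra twist in the framing $tb-1$ on the lattice. The dg category is a variant of the derived trace of Gorsky, Hogancamp and Wedrich [GHW]. The factorization adapts an argument of Keller and Nicolás [KN].

### 1.2. The extension and its link homology

Let
$$R=\mathbb Q[\alpha],\qquad A=R[X]/(X^2-\alpha^2),\qquad \epsilon(1)=0,\quad \epsilon(X)=1 .$$
This is the base change $\alpha_1=\alpha$, $\alpha_2=-\alpha$ of the extension $(R_\alpha,A_\alpha)$ in [KR]. Its discriminant is $4\alpha^2$. Over $R'=R[\alpha^{-1}]$ it is separable, with idempotents $(\alpha\pm X)/2\alpha$.

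Write $C(T)$ for the complex of an oriented tangle and $\mathrm H(L)$ for the homology of a link. Setting $\alpha=0$ in the complex gives Khovanov homology $Kh(L)$, and setting $\alpha=1$ gives Lee homology. Gradings follow [BN]: $X$ and $\alpha$ have quantum degree $-2$, and a link cobordism has degree $\chi$. This sign is opposite to that of [KR, MWW1]. Homological and quantum shifts are denoted by powers of $t$ and $q$.

An element of homological degree $h$ and quantum degree $j$ has *level*
$$\ell=j-h .$$

We use the version of the theory built from Blanchet's foams [Bl], which is functorial for tangle cobordisms with no sign ambiguity [ETW]. Its categories and tangle complexes are equivalent to Bar-Natan's [BHPW].

*Flat tangles.* Endpoints of tangles will come in even groups, oriented alternately. Let $\mathcal T(k,l)$ be the category of crossingless oriented tangles with $k$ bottom and $l$ top endpoints. It is Morita equivalent to the arc algebra on $k+l$ points. Morphisms between tangles without circles have quantum degree at most zero, and those of degree zero are spanned by identities. The *through-degree* of a flat tangle is its number of arcs joining bottom to top. The Temperley–Lieb generators are denoted $e_j$.

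*Colorings.* A coloring of a link is a decomposition $L=L_+\cup L_-$ into sublinks. By [Lee, BNM], $\mathrm H(L)[\alpha^{-1}]$ is a direct sum of free $R'$-modules of rank one, indexed by colorings. Dots on $L_\pm$ act on the corresponding summand by $\pm\alpha$, and the summand lies in homological degree $2\,\mathrm{lk}(L_+,L_-)$.

### 1.3. Cables and two-handles

Fix a Stein two-handlebody $W$ with Legendrian link $\Lambda=\Lambda_1\cup\dots\cup\Lambda_m$, so that $H_2(W)=\mathbb Z^m$. Let $n=(n_1,\dots,n_m)$ be a tuple of even non-negative integers and put $|n|=\sum n_i$. Replace each $\Lambda_i$ by $n_i$ parallel copies, oriented alternately, and take the mirror image. Denote the result by

- $K_n$ if the copies follow the contact framing;
- $L_n$ if they follow the framing $tb-1$.

Thus $L_n$ is obtained from $K_n$ by inserting a right-handed full twist in each cable. The mirror image accounts for the convention of [MWW1]. These framed cables have total writhe zero, so no further grading shift is needed.

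An annulus between two adjacent strands of the $i$-th cable induces a map $\mathrm H(L_{n'})\to\mathrm H(L_n)$, where $n'$ is $n$ with $n_i$ decreased by two. We write $u$ for such a map, and $\psi$ if the annulus carries a dot. Undotted annuli in both directions give a Temperley–Lieb action on each cable, and so Jones–Wenzl projectors act.

Let $\mathcal S^{Lee}(W)$ be the lasagna module built from Lee homology. We use three known facts.

**(S1)** [MN, RW] Capping $L_n$ with $|n|$ cores turns $y\in\mathrm H(L_n)$ into classes $[y]\in\mathcal S(W)$ and $[y]_{Lee}\in\mathcal S^{Lee}(W)$, of homology class zero. The class $[y]$ depends only on the image of $y$ in $Kh(L_n)$, and its quantum degree exceeds that of $y$ by $|n|$. In both modules $[uy]=0$, and $[\psi y]=[y]$ once the sign of $\psi$ is normalized.

**(S2)** [MN, HRW] The part of $\mathcal S(W)$ in homology class zero is the direct limit of the images of the Jones–Wenzl projectors on $Kh(L_n)$, along the projected maps $\psi$. In particular, if $[y]=0$, then some composition of maps $\psi$ and projectors kills the image of $y$ in $Kh(L_n)$.

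**(S3)** [RW, MWW2] The part of $\mathcal S^{Lee}(W)$ in homology class zero has a basis $x_\gamma$, $\gamma\in H_2(W)$. Suppose that a filling is colored by the two idempotents and has the corresponding Lee generators as inputs. Then it is a nonzero multiple of $x_\gamma$, where $\gamma$ is the class of its part colored $+$.

The next statement is proved in Section 3.

**Proposition 1.4.** *If $y\in\mathrm H(L_n)$ is homogeneous of level greater than $-|n|$, then $[y]_{Lee}=0$.*

**Corollary 1.5.** *If $y\in \mathrm H(L_n)$ is homogeneous of level $-|n|$ and $[y]_{Lee}\ne0$, then $[y]\neq0$.*

*Proof.* Suppose that $[y]=0$. Apply to $y$ the composition in (S2), regarded as a combination of cobordism maps over $R$. We obtain $y'\in\mathrm H(L_{n'})$ of level $-|n'|$ whose image in $Kh(L_{n'})$ is zero. Hence $y'=\alpha y''$, where $y''$ has level $2-|n'|$.

A Jones–Wenzl projector is the identity plus terms that end with an undotted annulus. By (S1),
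$$[y'']_{Lee}=[y']_{Lee}=[y]_{Lee}\neq0 .$$
This contradicts Proposition 1.4. ∎

*Proof of Theorem 1.1.* For a Stein two-handlebody, apply Corollary 1.5 to $1\in\mathrm H(L_0)=R$, whose Lee class is nonzero by (S3).

A general Stein domain also has one-handles [Go]. Cancel them by attaching further Legendrian two-handles [CE, Chapter 12]. This embeds $W$ in a Stein two-handlebody $W'$. The induced map $\mathcal S(W)\to\mathcal S(W')$ preserves the empty filling. ∎

*Proof of Theorem 1.3.* Let $T_r$ consist of $2r$ parallel copies of $T$, with $r$ of each orientation. Expand it over its colorings. By (S3), its Lee class is a combination of the $x_{j[T]}$ with $|j|\le r$. Exactly one coloring contributes to $x_{r[T]}$. The Lee classes of $T_1,T_2,\dots$ are therefore linearly independent.

Isotope $T_r$ so that it meets each two-handle in alternately oriented parallel cores. The remaining surface in $B^4$ gives a class of bidegree $(0,-|n|)$ in some $\mathrm H(L_n)$, which represents $T_r$ in both lasagna modules. Using $\psi$, we can take the same $n$ for finitely many $r$. Corollary 1.5 then shows that every nontrivial linear combination of the $T_r$ is nonzero in $\mathcal S(W)$. ∎

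## 2. Full twists and arc algebras

### 2.1. Ng's bound

Ng [Ng] proved that the Khovanov homology of an oriented Legendrian link lies in levels at least $tb$, the writhe of its front minus the number of right cusps. By duality, the rational Khovanov homology of the mirror image lies in levels at most $-tb$.

**Lemma 2.1.** *The module $\mathrm H(K_n)$ lies in levels at most zero.*

*Proof.* The link $K_n$ is the mirror image of a link of Legendrian push-offs of the components of $\Lambda$. Each cable has equally many strands of each orientation, so this link has total $tb$ equal to zero. This gives the bound for $Kh(K_n)$.

The complex $C(K_n)$ is homotopy equivalent to one with underlying module $Kh(K_n)\otimes R$, and $\alpha$ has level $-2$. ∎

### 2.2. The full twist

In the rest of this section $n$ is a single even integer. Let $F_n$ be the complex of the right-handed full twist on $n$ alternately oriented strands. Pulling a cup through the twist gives an equivalence, with no shift,
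$$F_n\,\mathrm{cup}_j\simeq \mathrm{cup}_j\,F_{n-2}. \tag{1}$$
The next lemma is a variant of Rozansky's estimates [Roz].

**Lemma 2.2.** *For $n\geq2$ there is an exact triangle*
$$F_nQ_n\longrightarrow F_n\longrightarrow t^{-n^2/2}q^{-n^2/2-n}\,\mathrm{id}_n . \tag{2}$$
*Here $Q_n$ is a complex in degrees at most zero whose terms have through-degree less than $n$. Its term $Q_n^0$ is a sum of objects $q^{-1}e_j$, on which the first map is a multiple of the saddle $e_j\to\mathrm{id}_n$.*

*For any flat tangle $D$, the complex $F_nD$ is equivalent to one in which a term of through-degree $k$ has homological degree at most $-k^2/2$.*

*Proof.* The inverse twist has $n^2/2$ positive and $n^2/2-n$ negative crossings. The last term of its cube of resolutions is $t^{n^2/2}q^{n^2/2+n}\mathrm{id}_n$. The preceding term is a sum of shifted $e_j$, mapping to it by saddles. Every term but the last has through-degree less than $n$. This gives a triangle
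$$Q_n\longrightarrow\mathrm{id}_n\longrightarrow t^{-n^2/2}q^{-n^2/2-n}F_n^{-1},$$
and composing with $F_n$ gives (2).

We prove the second statement by induction on $n$. If $D$ has a cup at the top, use (1). Taking iterated cones gives the same estimate for $F_nQ_n$. The triangle (2) then gives it for $F_n$, and so for the remaining $D$. ∎

### 2.3. Hochschild homology

We place $HH_i$ in homological degree $-i$.

**Lemma 2.3.** *At $\alpha=0$, the Hochschild homology of $\mathcal T(k,l)$ lies in levels at most zero. Its part of level zero lies in homological degree zero.*

*Proof.* Call these two properties $(*)$, and put $n=k+l$. The case $n=0$ is clear.

By Rozansky's theorem [Roz], see also [MMSW, Theorem 4.1], in any fixed range of homological degrees this Hochschild homology is the Khovanov homology of the closure of $F_n^N$, for large $N$. The isomorphism preserves the quantum grading, with identity morphisms in degree zero. So it suffices to prove $(*)$ for these closures, with $N\geq2$. We use an induction in the style of [Ren].

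For $0\le j\le n-1$, let $C_{n,j}$ be the complex of the closure of
$$F_n^N\sigma_1^{-1}\cdots\sigma_j^{-1}.$$
Here each $\sigma_i^{-1}$ stands for Bar-Natan's complex $[q^{-1}e_i\to\mathrm{id}]$, with the identity in bidegree $(0,0)$. Put $C_{0,0}=\mathbb Q$.

The complex $C_{n,n-1}$ is a shift of the Khovanov complex of the torus knot $T(n,Nn-1)$. The mirror image of this knot has a Legendrian representative with $tb=-n(Nn-1)$ [EH]. Relative to the braid orientation, our normalization changes the level by $-n^2$ for each full twist and by $+1$ for each $\sigma_i^{-1}$. By Ng's bound, the homology of $C_{n,n-1}$ lies in levels at most
$$n(Nn-1)-Nn^2+(n-1)=-1 .$$
So it satisfies $(*)$.

Resolving the last crossing gives a triangle $C'\to C_{n,j-1}\to C_{n,j}$, where $C'$ is the closure of $q^{-1}F_n^N\sigma_1^{-1}\cdots\sigma_{j-1}^{-1}e_j$. Pull the cup of $e_j$ around the closure, using (1) and the centrality of the full twist.

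- If $j=1$, a circle splits off, and $C'\simeq(1\oplus q^{-2})\,C_{n-2,0}$.
- If $j\ge2$, the crossing $\sigma_{j-1}^{-1}$ becomes a kink. Its complex is $[q^{-1}\mathrm{id}\to(q\oplus q^{-1})\mathrm{id}]\simeq q\,\mathrm{id}$, so $C'\simeq C_{n-2,j-2}$.

Property $(*)$ is preserved by extensions. It follows for all $C_{n,j}$ by induction on $n$ and downward induction on $j$. ∎

## 3. A dg category of cables

### 3.1. Construction

Choose a braid $\beta$ on $b$ strands whose closure, with the blackboard framing, is the mirror image of $\Lambda$ with its contact framing. Markov stabilizations of either sign adjust the framing, so such a braid exists. Let $\pi$ be its permutation.

A *width* is a tuple $\mathbf k$ of $b$ even non-negative integers. Let $\beta^{\mathbf k}$ be the corresponding cable of $\beta$, with each group of strands oriented alternately. Put
$$\mathcal Y(\mathbf k,\mathbf l)=\bigotimes_{j=1}^b\mathcal T(k_j,l_j).$$
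Objects of this category are $b$ flat tangles placed side by side. A *cabled diagram* is a composite $Y\beta^{\mathbf k}Y'$, with $Y$ and $Y'$ of this kind. For cabled diagrams with the same boundary, let $\operatorname{Hom}(Z,Z')$ be the complex of maps $C(Z)\to C(Z')$.

Sliding flat tangles along the cables gives homotopy equivalences
$$s_Y:\ Y\beta^{\mathbf k}\longrightarrow\beta^{\mathbf l}\,Y^\pi ,$$
where $Y^\pi$ has its factors permuted. By functoriality, up to homotopy they are natural in $Y$ and compatible with composition of flat tangles.

**Lemma 3.1.** *The complex $\operatorname{Hom}(Z,Z')$ has homology only in degree zero. For $Z=\beta^{\mathbf k}Y$ and $Z'=\beta^{\mathbf k}Y'$, this homology is the space of morphisms $Y\to Y'$.*

*Proof.* Slide all flat tangles below the braid. Composition with a braid is an autoequivalence of the homotopy category. ∎

Define a dg category $\mathcal A$ as follows. Its objects are cabled diagrams with the same width at the top and bottom. For $Z$ of width $\mathbf k$ and $Z'$ of width $\mathbf l$, consider the simplicial complex of $R$-modules with $r$-th term
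$$\bigoplus_{Y_0,\dots,Y_r\in\mathcal Y(\mathbf k,\mathbf l)}\operatorname{Hom}(Y_0Z,\,Z'Y_r)\otimes\operatorname{Hom}(Y_r,Y_{r-1})\otimes\dots\otimes\operatorname{Hom}(Y_1,Y_0). \tag{3}$$
This is the cyclic bar construction of $\mathcal Y(\mathbf k,\mathbf l)$ with coefficients in a dg bimodule. Let $\mathcal A(Z,Z')$ be its normalized total complex.

Two $r$-simplices compose by stacking the tangles $Y_i'Y_i$ and the morphisms between them. Their coefficients compose as
$$Y_0'Y_0Z\longrightarrow Y_0'Z'Y_r\longrightarrow Z''Y_r'Y_r .$$
By the interchange law this composition is simplicial. The Eilenberg–Zilber shuffle map makes $\mathcal A$ a dg category, as in [GHW].

By Lemma 3.1, the morphism complexes of $\mathcal A$ have no homology in positive degrees. We replace them by their truncations in degrees at most zero, so that there is a dg functor $\mathcal A\to H^0\mathcal A$.

*The module $\mathcal G$.* A module will mean a covariant dg functor from $\mathcal A$ to complexes of graded $R$-modules. Let $\mathcal G(Z)$ be the complex of the closure $\widehat Z$. A zero-simplex $f:YZ\to Z'Y$ acts by
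$$\widehat Z\longrightarrow\widehat{Y^\vee YZ}\xrightarrow{\ f\ }\widehat{Y^\vee Z'Y}=\widehat{Z'YY^\vee}\longrightarrow\widehat{Z'} .$$
Here $Y^\vee$ is the reflection of $Y$, and the outer maps are the unit and counit cobordisms. Simplices of positive dimension act by zero.

Isotopy invariance of foams shows that the two faces of a one-simplex act equally, and that the action respects composition. Hence $\mathcal G$ is a module.

*Basic objects.* For $n=(n_1,\dots,n_m)$, let $\beta_n$ be the cable with $n_i$ copies of each strand of the $i$-th component. We call these objects *basic*. We have $\mathcal G(\beta_n)=C(K_n)$.

Placing $F_{n_i}$ on one strand of each component gives a finite complex $Z_n$ of objects of $\mathcal A$. A module can be evaluated on such a complex by totalization, and
$$\mathcal G(Z_n)=C(L_n).$$

### 3.2. Morphisms

The identity of $YZY$ defines a *rotation* morphism $ZY\to YZ$ in $\mathcal A$. It is natural in $Z$, and $\mathcal G$ takes it to the planar isotopy of closures. It is invertible in $H^0\mathcal A$, with inverse obtained from the adjoint $Y^\vee$, as in any horizontal trace [BPW].

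Rotations and the maps $s_Y$ move flat tangles around their components. Gather them at one place on each component. If the resulting tangle factors through fewer strands, move one factor around the component and repeat. Finally, remove circles by delooping. This shows that every object is isomorphic in $H^0\mathcal A$ to a sum of quantum shifts of basic objects. In particular, quasi-isomorphisms of modules are detected on basic objects.

**Lemma 3.2.** *The homology of $\mathcal A(\beta_k,\beta_l)$ lies in levels at most zero. The parts of level zero lie in bidegree $(0,0)$ and form a semisimple $\mathbb Q$-linear category $\mathcal A^0$.*

*Proof.* By Lemma 3.1, the coefficient bimodule in (3) is quasi-isomorphic to the diagonal bimodule twisted by $\pi$.

For an algebra $B$, free over $R$, the Hochschild complex of $B^{\otimes r}$ twisted by a cyclic permutation computes the Hochschild homology of $B$. Indeed, it is the cyclic derived tensor product of $r$ diagonal bimodules. Applying this to each cycle of $\pi$ gives
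$$\mathcal A(\beta_k,\beta_l)\simeq\bigotimes_{i=1}^m C_*\big(\mathcal T(k_i,l_i)\big), \tag{4}$$
where $C_*$ is the Hochschild complex over $R$.

At $\alpha=0$ the claims about degrees follow from Lemma 2.3 and the Künneth formula. They hold over $R$ because the complexes are free and $\alpha$ has level $-2$.

The space $H^0\mathcal A(\beta_k,\beta_l)$ is a quotient of the sum of the spaces $\operatorname{Hom}(Y^\pi,Y)$, over tangles $Y$ without circles. Its part of quantum degree zero is therefore spanned by the classes of the $s_Y$ with $Y^\pi=Y$. Such a $Y$ amounts to one Temperley–Lieb diagram on each component of $\Lambda$.

These classes compose as Temperley–Lieb diagrams. A closed loop evaluates to the value of a torus, which is $\pm2$. Thus $\mathcal A^0$ is a quotient of a tensor power of the Temperley–Lieb category at this value. That category is semisimple over $\mathbb Q$. ∎

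Say that a module has level at most $r$, or at least $r$, if its homology on all basic objects does. By Lemma 2.1, $\mathcal G$ has level at most zero. The next lemma is a form of the weight structure in [KN].

**Lemma 3.3.** *If $\mathcal M$ has level at most zero and $\mathcal N$ has level at least two, then every morphism $\mathcal M\to\mathcal N$ of bidegree $(0,0)$ in the derived category vanishes.*

*Proof.* A *cell* is a shift of a direct summand of some $\mathcal A(\beta_k,-)$, with its generator in level at most zero. If $\mathcal P$ is a sum of cells, then
$$\operatorname{Hom}(\mathcal P,\mathcal N)=\operatorname{Hom}(\mathcal P[1],\mathcal N)=0, \tag{5}$$
since the shift $[1]$ raises levels by one.

The homology of $\mathcal M$ in level zero is an $\mathcal A^0$-module. By semisimplicity, it is a sum of summands of representable $\mathcal A^0$-modules. Lift these summands to cells, and add cells with generators in negative levels. We obtain a map $\mathcal P_0\to\mathcal M$ that is surjective on homology and bijective on homology in level zero.

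The kernel on homology lies in negative levels. Hence the cone $\mathcal M_1$ again has level at most zero, and $\mathcal M\to\mathcal M_1$ is zero on homology.

Repeat the construction to get $\mathcal M\to\mathcal M_1\to\mathcal M_2\to\cdots$. This sequence has acyclic homotopy colimit. So $\mathcal M$ is the homotopy colimit of the fibers of $\mathcal M\to\mathcal M_r$. Each fiber is a finite extension of sums of cells, and thus satisfies (5). The Milnor exact sequence finishes the proof. ∎

### 3.3. Inverting the discriminant

The *charge* of a coloring of a cable is the vector $\gamma\in\mathbb Z^m$ whose $i$-th entry is the signed number of strands colored $+$ in the $i$-th cable. The signed sum of the dots on a cross-section of this cable acts by $2\gamma_i\alpha$. Charge $\gamma$ requires at least
$$\kappa_i=2|\gamma_i|$$
strands in the $i$-th cable.

**Lemma 3.4.** *The category $\mathcal A[\alpha^{-1}]$ has homology only in degree zero. Its homology category is graded semisimple, and its simple summands are indexed by charges.*

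*Proof.* After inverting $\alpha$, the idempotents at the endpoints split $\mathcal T(k,l)$ into a product over colorings of the boundary. For a given coloring, the flat tangles that survive are those whose arcs join equal colors. They are all isomorphic over $R'$, up to shift, and each has endomorphism ring $R'$ once circles are removed [BNM].

Such a tangle exists exactly when the top and bottom charges agree. To see this, repeatedly join adjacent boundary points of the same color. If the process stops early, the remaining colors alternate, and the charges differ.

So each nonzero factor is Morita equivalent to $R'$. By (4), the morphisms between two colored basic objects lie in degree zero. They have rank one over $R'$ if the charges agree, and vanish otherwise.

Colored annuli create and remove adjacent pairs of strands of the same color. Creation followed by removal is a colored torus, whose value is a unit. Hence colored basic objects of equal charge are isomorphic. ∎

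It follows that $\mathcal G[\alpha^{-1}]$ is isomorphic in the derived category to its homology, which splits by charge:
$$\mathcal G[\alpha^{-1}]\simeq\bigoplus_\gamma\mathcal L_\gamma .$$
We compute degrees from linking numbers. A coloring of $L_n$ of charge $\gamma$ has homological degree
$$d_\gamma=2\,\gamma\cdot\gamma ,$$
where the product is the intersection form of $W$. A coloring of $K_n$ of charge $\gamma$ has degree
$$h_\gamma=d_\gamma+\sum_i\kappa_i^2/2 .$$
Thus $\mathcal L_\gamma$ is a module over $H^0\mathcal A$, placed in the single homological degree $h_\gamma$.

Let $\mathcal U_\gamma(\beta_n)\subset\mathcal L_\gamma(\beta_n)$ be the span of the elements of level at most zero. By Lemma 3.2 these lattices are preserved by all morphisms between basic objects. They therefore define a submodule $\mathcal U_\gamma\subset\mathcal L_\gamma$.

**Proposition 3.5.** *In the derived category of $\mathcal A$-modules, the map $\mathcal G\to\mathcal L_\gamma$ factors through $\mathcal U_\gamma$.*

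*Proof.* The link $K_n$ has an even number of components, so its quantum degrees are even. The integer $h_\gamma$ is even as well. Hence $\mathcal L_\gamma/\mathcal U_\gamma$ has level at least two. By Lemma 3.3, the composite $\mathcal G\to\mathcal L_\gamma/\mathcal U_\gamma$ vanishes. ∎

### 3.4. Proof of Proposition 1.4

Fix $\gamma$, and write $\mathcal U=\mathcal U_\gamma$ and $d=d_\gamma$. Let $\Phi_n(y)$ be the coefficient of $x_\gamma$ in $[y]_{Lee}$. By (S3), $\Phi_n$ factors through the homology of $\mathcal L_\gamma(Z_n)$, which lies in degree $d$. We also write $\Phi_n$ for the induced functional on $H^d\,\mathcal U(Z_n)$.

Evaluate the factorization of Proposition 3.5 on $Z_n$. It remains to prove the following claim.

*The functional $\Phi_n$ vanishes on all elements of $H^d\,\mathcal U(Z_n)$ of level greater than $-|n|$.*

The module $\mathcal U$ vanishes on a flat insertion whose through-degree on the $i$-th component is less than $\kappa_i$. By Lemma 2.2, $\mathcal U(Z_n)$ therefore has homology only in degrees at most
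$$h_\gamma-\sum_i\kappa_i^2/2=d .$$
The same bound holds after composing any of the twists with a flat tangle. We argue by induction on $|n|$.

*Case 1: $n_i<\kappa_i$ for some $i$.* Then $\mathcal U(Z_n)=0$.

*Case 2: $n_i=\kappa_i$ for all $i$.* The module $\mathcal U$ kills the first term of (2) on every component with $n_i>0$. So $\mathcal U(Z_n)$ is equivalent to a shift of $\mathcal U(\beta_n)$. The shift lowers levels by $|n|$, and there are no elements of level greater than $-|n|$.

*Case 3: $n_i>\kappa_i$ for some $i$.* Apply (2) on the $i$-th component. After evaluating $\mathcal U$, its third term has homology in degrees at most
$$d-(n_i^2-\kappa_i^2)/2<d .$$
The terms of $Q_{n_i}$ in negative degrees also contribute only below degree $d$. Hence $H^d\,\mathcal U(Z_n)$ is spanned by the images of the saddles $q^{-1}F_{n_i}e_j\to F_{n_i}$.

Let $n'$ be $n$ with $n_i$ decreased by two. Use (1), and move the cup of $e_j$ around the component until it meets the cap. This identifies the source of the saddle with $(1\oplus q^{-2})Z_{n'}$, in the homotopy category of complexes over $\mathcal A$. Under $\mathcal G$, the two resulting maps $Z_{n'}\to Z_n$ are, up to scalars, the annulus maps $u$ and $\psi$.

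So an element of level greater than $-|n|$ is a sum of terms $uy'$ and $\psi y''$. Since $\psi$ has quantum degree $-2$, each $y''$ has level greater than $-|n|+2=-|n'|$. By (S1) and the inductive hypothesis,
$$\Phi_n(uy')=0,\qquad \Phi_n(\psi y'')=\Phi_{n'}(y'')=0 .$$

This proves the claim for every $\gamma$, and with it Proposition 1.4. ∎

*Remark:* The proof uses characteristic zero in (S2) and in the semisimplicity of $\mathcal A^0$. It does not apply to closed manifolds, and it leaves open whether the module of the K3 surface is nonzero.

## References

[BN] D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005).

[BNM] D. Bar-Natan and S. Morrison, *The Karoubi envelope and Lee's degeneration of Khovanov homology*, Algebr. Geom. Topol. 6 (2006).

[BHPW] A. Beliakova, M. Hogancamp, K. Putyra and S. Wehrli, *On the functoriality of sl(2) tangle homology*, Algebr. Geom. Topol. 23 (2023).

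[BPW] A. Beliakova, K. Putyra and S. Wehrli, *Quantum link homology via trace functor I*, Invent. Math. 215 (2019).

[Bl] C. Blanchet, *An oriented model for Khovanov homology*, J. Knot Theory Ramifications 19 (2010).

[CE] K. Cieliebak and Y. Eliashberg, *From Stein to Weinstein and back*, AMS Colloquium Publications 59 (2012).

[ETW] M. Ehrig, D. Tubbenhauer and P. Wedrich, *Functoriality of colored link homologies*, Proc. Lond. Math. Soc. 117 (2018).

[EH] J. Etnyre and K. Honda, *Knots and contact geometry I: torus knots and the figure eight knot*, J. Symplectic Geom. 1 (2001).

[Go] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).

[GHW] E. Gorsky, M. Hogancamp and P. Wedrich, *Derived traces of Soergel categories*, Int. Math. Res. Not. (2022).

[HRW] M. Hogancamp, D. Rose and P. Wedrich, *A Kirby color for Khovanov homology*, arXiv:2210.05640.

[KN] B. Keller and P. Nicolás, *Weight structures and simple dg modules for positive dg algebras*, Int. Math. Res. Not. (2013).

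[KR] M. Khovanov and L.-H. Robert, *Link homology and Frobenius extensions II*, Fund. Math. 256 (2022).

[Lee] E. S. Lee, *An endomorphism of the Khovanov invariant*, Adv. Math. 197 (2005).

[MMSW] C. Manolescu, M. Marengon, S. Sarkar and M. Willis, *A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds*, Duke Math. J. 172 (2023).

[MN] C. Manolescu and I. Neithalath, *Skein lasagna modules for 2-handlebodies*, J. Reine Angew. Math. 788 (2022).

[MaWW] C. Manolescu, K. Walker and P. Wedrich, *Skein lasagna modules and handle decompositions*, Adv. Math. 425 (2023).

[MWW1] S. Morrison, K. Walker and P. Wedrich, *Invariants of 4-manifolds from Khovanov–Rozansky link homology*, Geom. Topol. 26 (2022).

[MWW2] S. Morrison, K. Walker and P. Wedrich, *Invariants of surfaces in smooth 4-manifolds from link homology*, arXiv:2401.06600.

[Ng] L. Ng, *A Legendrian Thurston–Bennequin bound from Khovanov homology*, Algebr. Geom. Topol. 5 (2005).

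[Ren] Q. Ren, *Lee filtration structure of torus links*, arXiv:2305.16089.

[RW] Q. Ren and M. Willis, *Khovanov homology and exotic 4-manifolds*, arXiv:2402.10452.

[Roz] L. Rozansky, *A categorification of the stable SU(2) Witten–Reshetikhin–Turaev invariant of links in $S^2\times S^1$*, arXiv:1011.1958.

[SZ] I. Sullivan and M. Zhang, *Kirby belts, categorified projectors, and the skein lasagna module of $S^2\times S^2$*, arXiv:2402.01081.
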